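# The homotopy groups of the algebraic K-theory of the sphere spectrum at the prime 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blumberg and Mandell computed $K_*(\mathbb S)\otimes\mathbb Z[1/2]$ in terms of $\pi_*\mathbb S$, $\pi_*\mathbb CP^\infty_{-1}$ and $K_*(\mathbb Z)$. We settle the remaining prime and obtain an integral formula in every degree. Their short exact sequence persists at $2$, but fails to split exactly in degrees $3$ and $5$ modulo $8$. We also determine the kernel of the $2$-adic cyclotomic trace and the cokernel of $K_*(\mathbb S)\to K_*(\mathbb Z)$.

## 1. Introduction

Write $K(\mathbb S)\simeq\mathbb S\vee Wh$, where $Wh$ is the smooth Whitehead spectrum of a point. Let $P=\mathbb CP^\infty_{-1}$ be the Thom spectrum of minus the Hopf line bundle $H$.

### Previous results

For odd $p$, Blumberg and Mandell [BM, Theorems 1.1, 1.2] proved that the $p$-completed sequence

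$$0\to K_m(\mathbb S)\to TC_m(\mathbb S)\oplus K_m(\mathbb Z)\to TC_m(\mathbb Z)\to0\tag{1}$$

is split exact. They deduced a formula for $K_m(\mathbb S)$ at $p$, extending the result of Rognes [R2] for odd regular primes.

At $p=2$, Bökstedt and Waldhausen [BW] computed $\pi_mWh$ for $m\le3$. Rognes [R1] identified the fiber $F$ of the cyclotomic trace and computed the cohomology of $Wh$. Using the Adams spectral sequence, he found $\pi_mWh$ for $m\le18$, with partial information slightly beyond. More recently, Blumberg–Mandell–Yuan [BMY] and Cho [C] described $F$ by Anderson duality.

To pass from $F$ to $K_*(\mathbb S)$ one needs a connecting homomorphism $\pi_*P\to\pi_*F$, and one must solve extension problems. To my knowledge, this has been done at $2$ only in low degrees. We do it in all degrees.

### New results

For $n\ge1$, let $w_n$ be the largest integer $w$ such that $a^n\equiv1\pmod w$ for all $a$ prime to $w$. Thus $w_n=2$ for odd $n$, and $w_{2k}$ is the denominator of $B_{2k}/4k$. For $m\geq 1$ put

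$$A_m=\begin{cases}\mathbb Z/w_{m/2}&m\equiv0,4,6\pmod 8,\\0&\text{otherwise.}\end{cases}$$

**Theorem A.** *For every $m\ge1$, the group $A_m$ is a direct summand of the finite group $\operatorname{tors}\pi_{m-1}P$. If $T_m$ is a complement, then integrally*

$$K_m(\mathbb S)\cong\pi_m\mathbb S\ \oplus\ \operatorname{coker}\big(\pi_m\mathbb S\to K_m(\mathbb Z)\big)\ \oplus\ T_m.$$

The isomorphism type of $T_m$ is determined by cancellation for finite abelian groups. As in [BM], the formula takes $\pi_*\mathbb S$, $\pi_*P$ and $K_*(\mathbb Z)$ as given.

**Theorem B.** *Complete at $2$ and let $m\ge0$.*

1. *The sequence (1) is exact. It splits if and only if $m\not\equiv3,5\pmod8$.*
2. *The kernel of $K_m(\mathbb S)\to TC_m(\mathbb S)$ is a direct summand $\mathbb Z/2$ if $m\equiv3\pmod8$, and is zero otherwise.*

**Theorem C.** *Integrally, the cokernel of the linearization map $K_m(\mathbb S)\to K_m(\mathbb Z)$ is*

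$$\begin{cases}\mathbb Z/2&m\equiv3\pmod8,\\ \mathbb Z/w_{2k}&m=4k+1,\ k\text{ odd},\\ \mathbb Z/(w_{2k}/2)&m=4k+1,\ k>0\text{ even},\\0&\text{otherwise.}\end{cases}$$

In degrees $5,9,13,17,21$ the orders are $24,120,504,240,264$.

The new content is the $2$-primary part of these theorems. The odd part of Theorem A is the theorem of [BM]. The odd part of Theorem C is closely related to work of Klein–Rognes [KR] and Madsen–Schlichtkrull [MS], and I claim no priority for it. I also take from those two papers the idea of constructing classes in $\pi_*P$ from the unitary group.

The main step is to divide both $P$ and $F$ by the bottom two cells of $P$. The $K(1)$-localized quotient of $F$ turns out to be $\Sigma^2KO$, and the connecting map becomes the realification of a complex $K$-theory class on $\mathbb CP^\infty$. Its effect in every degree is then forced by its effect on $\pi_2$.

## 2. Known results used in the proofs

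From now on, spectra and smash products are completed at a prime $p$, and $w_n$ and $A_m$ denote their $p$-parts. We write $L$ for $K(1)$-localization. The integral groups in Theorems A and C are finitely generated (see [Dw] for $K_m(\mathbb S)$), so we may work one prime at a time.

**(a) The trace square.** The square formed by the traces for $\mathbb S$ and $\mathbb Z$ and the two linearization maps is cartesian [Du]. The first nonzero homotopy group of the common fiber of the linearization maps is $\mathbb Z/p$, in degree $2p-2$ [W, KR]. In particular $TC_m(\mathbb S)\cong TC_m(\mathbb Z)$ for $m\le1$.

The augmentation $TC(\mathbb S)\to\mathbb S$ is split by the unit and has fiber $\Sigma P$ [BHM]. Let $\lambda:\Sigma P\to TC(\mathbb Z)$ be the restriction of linearization, and let $F$ be the common fiber of the traces. Identifying $Wh$ with the fiber of $K(\mathbb S)\to\mathbb S$ gives a cofiber sequence

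$$P\xrightarrow{f}F\to Wh\to\Sigma P.\tag{2}$$

Up to sign, $\Sigma f$ is $\lambda$ followed by the boundary map $TC(\mathbb Z)\to\Sigma F$. The spectrum $Wh$ is $2$-connected [BW].

**(b) $TC(\mathbb Z)$.** There is an equivalence of ring spectra $G:=L\,TC(\mathbb Z)\simeq LK(\mathbb Q_p)$. The group $TC_1(\mathbb Z)$ is the $p$-completion of $\mathbb Z_p^\times$, and $TC_m(\mathbb Z)\cong\pi_mG$ for $m\ge2$ ([HM], [RW], [We, Ch. VI]).

The multiplicative descent spectral sequence $H^s(\mathbb Q_p;\mathbb Z_p(t))\Rightarrow\pi_{2t-s}G$ of [T] collapses. For $n\ge1$ it gives

$$TC_{2n+1}(\mathbb Z)=H^1(\mathbb Q_p;\mathbb Z_p(n+1))\cong\mathbb Z_p\oplus\mathbb Z/w_{n+1},$$
$$TC_{2n}(\mathbb Z)=H^2(\mathbb Q_p;\mathbb Z_p(n+1))\cong\mathbb Z/w_n.$$

For odd $p$, let $\ell$ be the connective Adams summand. Then $TC(\mathbb Z)$ has wedge summands $\Sigma^{-1}\ell$ and $\Sigma^{2p-1}\ell$ [BM, (2.4)].

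**(c) Classes on $\mathbb CP^\infty$.** For $n\ge1$ there is a class $x_n\in\pi_{2n}\Sigma^\infty\mathbb CP^\infty_+$ of Hurewicz degree $n!$ with the following property. Its boundary in $\pi_{2n+1}\mathbb S$, for the cofiber sequence $S^{-2}\to P\to\Sigma^\infty\mathbb CP^\infty_+$, lies in the image of $J$.

Indeed, this boundary is the circle transfer. The equivariant $J$-map $U\to Q(\Sigma\mathbb CP^\infty_+)$ of Becker and Schultz is an isomorphism on homotopy modulo torsion, and its composite with the transfer is the complex $J$-map ([BS]; see also [KR, MS]).

*In (d)–(g) the prime is $2$.*

**(d) Topological $K$-theory.** For any spectrum $Z$, the localization $LZ$ is the fiber of $\psi^3-1$ on $KO\wedge Z$ [Bou].

Let $c$ be complexification and $r$ realification. For even $i$ put $r_i:KU\simeq\Sigma^iKU\to\Sigma^iKO$. Wood's equivalence $KO\wedge C\eta\simeq KU$ gives the cofiber sequence

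$$KO\xrightarrow cKU\xrightarrow{r_2}\Sigma^2KO\xrightarrow\eta\Sigma KO.$$

For even $i$, the map $r:\pi_iKU\to\pi_iKO$ has cokernel $\mathbb Z/2$ if $8\mid i$, and is onto otherwise.

We have $KU^1(KU)=KU^1(KO)=0$, and a self-map of $KU$ is determined by its effect on the groups $\pi_{2n}$ with $n>0$ (see [MST]). By Wood's equivalence it follows that $KO^{\rm odd}(KU)=0$.

**(e) $K(\mathbb Z)$.** By [Bö, RW] there is a cofiber sequence, with unital first map,

$$LK(\mathbb Z)\to KO\xrightarrow{c(\psi^3-1)}KU.\tag{3}$$

For $m\ge2$ we have $K_m(\mathbb Z)\cong\pi_mLK(\mathbb Z)$; the groups are listed below. For $m\ge1$ the unit maps $\pi_m\mathbb S$ onto $\operatorname{tors}K_m(\mathbb Z)$, except that the image has index $2$ when $m\equiv3\pmod8$ [We, Ch. VI].

**(f) The fiber of the trace.** We have $\pi_mF\cong\pi_mLF$ for $m\ge0$, and there is a cofiber sequence

$$LF\xrightarrow hKU\xrightarrow{\ \delta\ }\Sigma^4KO,\qquad\delta=r_4(\psi^3-1).\tag{4}$$

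This is due to Rognes [R1, §3]. It is also the Anderson dual of (3), by [BMY, §5] and [C].

Sequences (3) and (4) give the following table. The first row holds for $m\ge2$ and the second for $m\ge1$.

| $m \bmod 8$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|---|
| $K_m(\mathbb Z)$ | 0 | $\mathbb Z_2\oplus\mathbb Z/2$ | $\mathbb Z/2$ | $\mathbb Z/16$ | 0 | $\mathbb Z_2$ | 0 | $\mathbb Z/w_{(m+1)/2}$ |
| $\pi_mF$ | 0 | 0 | $\mathbb Z_2$ | $\mathbb Z/16$ | $\mathbb Z/2$ | $\mathbb Z/2$ | $\mathbb Z_2$ | $\mathbb Z/w_{(m+1)/2}$ |

**(g) Sullivan's splitting.** There is a $2$-local space $Y$, the image-of-$J$ space, with a based map $Y\to(Q_0S^0)_{(2)}$. For $i\ge3$ the composite $\pi_iY\to\pi_i\mathbb S\to\pi_iL\mathbb S$ is an isomorphism, and the image of $\pi_iY$ contains the image of the $J$-homomorphism ([Ma, V.4], [Bou]).

### A Chern character formula

At any prime, identify $KU^0(\mathbb CP^\infty_+)=\mathbb Z_p[[H-1]]$ with the $\mathbb Z_p$-valued measures on $\mathbb Z_p$, by $\mu\mapsto\int H^z\,d\mu(z)$. By the Thom isomorphism, every $g\in KU^0(P)$ has the form

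$$g=\frac a{H-1}+\mu,$$

where $a\in\mathbb Z_p$ is its degree on the bottom cell. Its Chern character is obtained by substituting $H=e^t$. So if $y\in\pi_{2n}P$ has Hurewicz degree $d$, with $n\ge0$, then

$$g_*(y)=\frac d{n!}\left(a\frac{B_{n+1}}{n+1}+\int z^n\,d\mu\right)\in\pi_{2n}KU=\mathbb Z_p,\tag{5}$$

where $B_1=-1/2$. The same formula with $a=0$ holds on $\mathbb CP^\infty$. Taking $g=H$ shows that $x_n$ is a generator modulo torsion.

## 3. The connecting map at $2$

In Sections 3 and 4, $p=2$. Let $X=S^{-2}\cup_\eta e^0$ be the $0$-skeleton of $P$, and let $C=P/X=\Sigma^\infty\mathbb CP^\infty$. We also write $x_n$ for the image of $x_n$ in $\pi_{2n}C$.

Both $P$ and $C$ have filtrations whose quotients are even suspensions of $C\eta$. By Wood's equivalence, $KO^{\rm odd}(C)=0$, and $\pi_*(KO\wedge P)$ is even and torsion-free. The latter fact and (d) imply that

$$\pi_{2n}LP\text{ is torsion-free for every }n.\tag{6}$$

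**Lemma 3.1.** *There is a map of cofiber sequences*

$$\begin{array}{ccccc}LX&\longrightarrow&KU&\xrightarrow{\ \theta\ }&KU\\ \downarrow{\scriptstyle f}&&\|&&\downarrow{\scriptstyle r_4}\\ LF&\xrightarrow{\ h\ }&KU&\xrightarrow{\ \delta\ }&\Sigma^4KO\end{array}$$

*in which $\theta$ acts on $\pi_{4k-2}$ and $\pi_{4k}$ by $9^k-1$. The cofiber of $LX\to LF$ is $\Sigma^2KO$.*

*Proof.* Write $hf=a/(H-1)+\mu$. The maps $\pi_0P\to\pi_0F\to\pi_0KU$ are isomorphisms, by (2), (4) and the connectivity of $Wh$. The generator of $\pi_0P$ has Hurewicz degree $2$. By (5), $-a+2\mu(\mathbb Z_2)$ is therefore a unit. Hence $a$ is a unit, that is,

$$hf\text{ is an isomorphism on }\pi_{-2}.\tag{7}$$

We claim that the $KO$-linear extension $KO\wedge X\to KU$ of $hf|_X$ is an equivalence. It differs from a unit multiple of Wood's equivalence by a multiple of the composite
$$KO\wedge X\to KO\xrightarrow cKU,$$
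whose first map collapses $X$ to its top cell. On homotopy groups that first map has image $\ker\eta=\operatorname{im}r$, and $cr$ is zero modulo $2$. This proves the claim.

Transport $(\psi^3-1)\wedge X$ along this equivalence to define $\theta$. This gives the top row. Rationally $X$ is $S^{-2}\vee S^0$, so both $\pi_{4k-2}$ and $\pi_{4k}$ of $KO\wedge X$ come from $\pi_{4k}KO$. Thus $\theta$ acts as stated.

Let $b:KU\to\Sigma^4KO$ be the induced map of cofibers, so that $b\theta=r_4(\psi^3-1)$. Cancelling $9^k-1$ shows that $b$ and $r_4$ agree on $\pi_{4k}$ for $k>0$. Both $cb$ and $cr_4$ vanish on $\pi_{4k+2}$, since $\pi_{4k-2}KO$ is finite. By (d), $cb=cr_4$. Since $KO^5(KU)=0$, it follows that $b=r_4$.

Finally, the cofiber of $LX\to LF$ is the fiber of $b$, which is $\Sigma^2KO$. ∎

The top row gives

$$\pi_{2n}LX=0\quad(n\ge1),\qquad\pi_{4k-3}LX\cong\pi_{4k-1}LX\cong\mathbb Z/w_{2k}\quad(k\ge1).\tag{8}$$

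For odd $m\ge1$, the map $\pi_mLX\to\pi_mLF$ is the map $\operatorname{coker}\theta\to\operatorname{coker}\delta$ induced by $r_4$ on $\pi_{m+1}$. Its cokernel is therefore that of $r:\pi_{m-3}KU\to\pi_{m-3}KO$. Comparing orders with the table gives the following.

**Corollary 3.2.** *For odd $m\ge1$, the map $\pi_mLX\to\pi_mLF$ has image isomorphic to $A_{m+1}$. Its cokernel is $\mathbb Z/2$ if $m\equiv3\pmod8$ and zero otherwise. It is injective if $m\equiv3\pmod4$.*

Lemma 3.1 also gives a map of cofiber sequences

$$\begin{array}{ccccccc}X&\to&P&\to&C&\xrightarrow{\ d\ }&\Sigma X\\ \downarrow&&\downarrow{\scriptstyle f}&&\downarrow{\scriptstyle\bar f}&&\downarrow\\ LX&\to&LF&\xrightarrow{\ q\ }&\Sigma^2KO&\xrightarrow{\ d'\ }&\Sigma LX.\end{array}\tag{9}$$

**Lemma 3.3.** *The map $\bar f$ factors as $C\xrightarrow vKU\xrightarrow{r_2}\Sigma^2KO$, and $v_*(x_n)$ generates $\pi_{2n}KU$ for every $n\ge1$.*

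*Proof.* The obstruction to the factorization lies in $KO^1(C)=0$.

Since $Wh$ is $2$-connected, $\pi_1P\cong\pi_1F=0$ and $\pi_2P\to\pi_2F$ is onto. Now
$$\pi_1X=\pi_3\mathbb S/(\eta^3)=\mathbb Z/4,\qquad\pi_1LX=\mathbb Z/8.$$
So in (9), the image of $\pi_2P$ in $\pi_2C=\mathbb Z_2$ has index $4$, while its image in $\pi_2\Sigma^2KO=\mathbb Z_2$ has index $8$. Hence $\bar f$ is twice a unit on $\pi_2$. So is $r_2$, and therefore $v_*(x_1)$ is a unit.

Regard $v$ as a measure. By (5),
$$v_*(x_n)=\int z^n\,dv\equiv\int z\,dv=v_*(x_1)\pmod2.\qquad∎$$

The next lemma lets us pass from localized information to actual homotopy classes.

**Lemma 3.4.** *For $m\ge3$ there is a subgroup $I_m\subset\pi_mX$ that maps isomorphically onto $\pi_mLX$, such that $d(x_n)\in I_{2n-1}$ for all $n\ge2$. Consequently, for $n\ge2$ and $a\in\mathbb Z_2$, the class $ax_n$ lifts to $\pi_{2n}P$ if and only if $d'\bar f(ax_n)=0$.*

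*Proof.* The Spanier–Whitehead dual of $X$ is $C\eta$. Put $W=\Sigma^{m-2}\mathbb CP^2$, a suspension with cells in dimensions $m$ and $m+2$. Then
$$\pi_mX=[W,\Omega^\infty\mathbb S],\qquad\pi_mLX=[W,\Omega^\infty L\mathbb S].$$
Since $W$ is a suspension, the maps of spaces in (g) induce homomorphisms
$$[W,Y]\to\pi_mX\to\pi_mLX.$$
Their composite is an isomorphism, by the five lemma applied to the two cells of $W$. Let $I_m$ be the image of the first map.

By (c), $d(x_n)$ is the image under $S^{-2}\to X$ of an element of $\operatorname{im}J$. This inclusion is dual to the collapse $W\to S^{m+2}$, where $m=2n-1$. Elements of $\operatorname{im}J$ lift to $Y$, so $d(x_n)\in I_{2n-1}$. Thus $d(ax_n)$ vanishes exactly when its localization $d'\bar f(ax_n)$ does. ∎

**Proposition 3.5.** *Let $f_m:\pi_mP\to\pi_mF$ be induced by $f$, with $m\ge1$.*

1. *For even $m$, the map $f_m$ is onto and vanishes on torsion.*
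2. *For odd $m$, the image of $f_m$ equals the image of $\pi_mLX$, and the surjection $\pi_mP\to\operatorname{im}f_m\cong A_{m+1}$ splits.*
3. *For $m\equiv3\pmod8$, the subgroup $\operatorname{coker}f_m\cong\mathbb Z/2$ of $\pi_mWh$ is a direct summand.*
4. *For even $n\ge2$, the class $x_n$ lifts to some $y_n\in\pi_{2n}P$. If $n\equiv2\pmod4$, then $f_{2n}(y_n)\ne0$.*

*Proof.* The cases $m=1,2$ follow from the table and the connectivity of $Wh$. Assume $m\ge3$.

(1) Let $m=2n$. By (8), $q$ is injective on $\pi_{2n}$.

Its image lies in $r_2(\pi_{2n}KU)$. By (d), this needs checking only when $m\equiv2\pmod8$. In that case $\pi_{m-1}LX=\mathbb Z/8$ and $\pi_{m-1}LF=0$. So $\operatorname{im}q$ has index $8$ in $\mathbb Z_2$, while $\operatorname{im}r_2$ has index $2$.

Let $z\in\pi_{2n}F$. Lemma 3.3 gives $q(z)=\bar f(ax_n)$ for some $a\in\mathbb Z_2$. Since $d'q=0$, Lemma 3.4 lifts $ax_n$ to some $y\in\pi_{2n}P$. Then $f(y)=z$, because $q$ is injective.

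Moreover $qf$ factors through the torsion-free group $\pi_{2n}KU$. Hence $f_m$ kills torsion.

(2) The map $\bar f$ is zero on odd homotopy groups, since it factors through $KU$. Thus $\operatorname{im}f_m$ lies in the image of $\pi_mLX$. The subgroup $I_m$ gives the reverse inclusion.

For $m\equiv1\pmod8$ the image is zero. For $m\equiv3\pmod4$, the group $I_m$ maps isomorphically onto the image by Corollary 3.2, and this gives a splitting.

Let $m=2n-1\equiv5\pmod8$. Then $\bar f(x_n)$ generates $\pi_{2n}\Sigma^2KO$, by Lemma 3.3 and (d). So the kernel of $I_m\to\pi_mF$ is generated by $d(x_n)$, which dies in $\pi_mP$. The image of $I_m$ in $\pi_mP$ therefore maps isomorphically onto $\operatorname{im}f_m$.

(3) The cokernel is $\mathbb Z/2$ by part (2) and Corollary 3.2. Since $\eta r_2=0$, the map $\eta q:F\to\Sigma KO$ is null on $P$. It therefore extends to a map $\rho:Wh\to\Sigma KO$.

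By (8), $q:\pi_mF\to\pi_{m-2}KO=\mathbb Z/2$ is onto. Also $\eta:\pi_{m-2}KO\to\pi_{m-1}KO$ is an isomorphism. So $\rho_*:\pi_mWh\to\mathbb Z/2$ restricts to an isomorphism on $\operatorname{coker}f_m$.

(4) Here $2n-1\equiv3\pmod4$, so $d'$ vanishes on $\pi_{2n}$ by Corollary 3.2. Lemma 3.4 gives the lift $y_n$. If $n\equiv2\pmod4$, then $qf(y_n)=\bar f(x_n)$ generates $\pi_{2n-2}KO=\mathbb Z/2$. ∎

## 4. Proofs of Theorems A and B

### Proof of Theorem A

First let $p=2$. By (e), the cokernel of $\pi_m\mathbb S\to K_m(\mathbb Z)$ is $\mathbb Z/2$ for $m\equiv3\pmod8$, is $\mathbb Z_2$ for $m\equiv1\pmod4$ with $m\ge5$, and is zero for all other $m\geq 1$. We must show that $\pi_mWh$ is the sum of this group and $T_m$.

For $m\le2$ all three groups vanish. For $m\ge3$, use the exact sequence

$$0\to\operatorname{coker}f_m\to\pi_mWh\to\ker f_{m-1}\to0.$$

By Proposition 3.5 and Corollary 3.2, its first term is a direct summand $\mathbb Z/2$ for $m\equiv3\pmod8$, and is zero otherwise.

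If $m$ is even, then $\pi_{m-1}P$ is finite. Proposition 3.5(2) gives $\pi_{m-1}P\cong A_m\oplus\ker f_{m-1}$, so $\ker f_{m-1}\cong T_m$.

If $m$ is odd, then $A_m=0$ and $\pi_{m-1}P\cong\mathbb Z_2\oplus T_m$. By Proposition 3.5(1) and the table, $\ker f_{m-1}$ is $T_m$ for $m\equiv3\pmod4$, and is isomorphic to $\mathbb Z_2\oplus T_m$ for $m\equiv1\pmod4$. This proves the theorem at $2$.

Now let $p$ be odd, and let $j$ be the connective image-of-$J$ spectrum. There are splittings
$$P\simeq\mathbb S\vee\overline P,\qquad K(\mathbb Z)\simeq j\vee K^{\rm red},\qquad\pi_*\mathbb S\cong\pi_*j\oplus\pi_*\mathrm{cok}J.$$
Theorem 1.2(b) of [BM] states that
$$\operatorname{tors}K_m(\mathbb S)\cong\operatorname{tors}\big(\pi_m\mathbb S\oplus\pi_mK^{\rm red}\oplus\pi_{m-1}\mathrm{cok}J\oplus\pi_{m-1}\overline P\big).$$
Here $\pi_mK^{\rm red}$ is the cokernel of the unit, and $\operatorname{tors}\pi_{m-1}j\cong A_m$. This is the torsion part of our formula. The ranks agree because $K(\mathbb S)\to K(\mathbb Z)$ is a rational equivalence. ∎

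### Proof of Theorem B

The kernel of the trace is $\operatorname{coker}f_m$, so part (2) has just been proved.

*Exactness.* By the Mayer–Vietoris sequence, it suffices to show that the last map of (1) is onto for every $m$. Equivalently, the image of $TC_m(\mathbb Z)\to\pi_{m-1}F$ must equal its subgroup $\operatorname{im}f_{m-1}$. This is clear when $f_{m-1}$ is onto. In the remaining case $m\equiv4\pmod8$, both $TC_m(\mathbb Z)$ and $\operatorname{im}f_{m-1}$ have order $8$.

*Splitting.* For $m\le1$ we have $TC_m(\mathbb S)\cong TC_m(\mathbb Z)$, so (1) splits. For $m\ge2$ we consider the residue of $m$ modulo $8$.

- **$m\equiv1,2$.** The table and (b) give $K_m(\mathbb Z)\cong TC_m(\mathbb Z)$, so (1) splits.

- **$m\equiv0,4,6$.** The surjection $TC_m(\mathbb Z)\to\operatorname{im}f_{m-1}$ is between groups of order $w_{m/2}$, so it is bijective. Proposition 3.5(2) gives a splitting.

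- **$m\equiv7$.** Since $f_m$ is onto, the finite group $K_m(\mathbb Z)$ injects into $TC_m(\mathbb Z)$. The cokernel embeds in $\pi_{m-1}F=\mathbb Z_2$, so it is free. Hence (1) splits.

- **$m\equiv5$.** By (6) and (b), the torsion of $\pi_m\Sigma P$ dies in $TC_m(\mathbb Z)$. So does $\pi_m\mathbb S$, because $K_m(\mathbb Z)$ is torsion-free. The element of order $2$ in $TC_m(\mathbb Z)$ therefore has no torsion preimage, and (1) does not split.

- **$m\equiv3$.** By exactness, the kernel of $K_m(\mathbb Z)=\mathbb Z/16\to TC_m(\mathbb Z)$ is $\operatorname{coker}f_m=\mathbb Z/2$. Its image is thus the whole torsion subgroup $\mathbb Z/8$. Elements of $K_m(\mathbb Z)$ killed by $8$ map into $2\mathbb Z/8$. By (6) and (e), so does all the torsion of $TC_m(\mathbb S)$. A generator of $\mathbb Z/8$ therefore has no preimage killed by $8$, and (1) does not split. ∎

The last case has a further consequence. For $m\equiv3\pmod8$ the group $\pi_mWh$ is finite, so by (6) it dies in $TC_m(\mathbb Z)$. Its image in $K_m(\mathbb Z)=\mathbb Z/16$ therefore has order at most $2$. Together with (e), this gives

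$$\operatorname{coker}\big(K_m(\mathbb S)\to K_m(\mathbb Z)\big)\cong\mathbb Z/2\qquad(p=2,\ m\equiv3\bmod8).\tag{10}$$

## 5. An obstruction to lifting from $\mathbb Z$ to $\mathbb S$

Now let $p$ be any prime, and let $\mathbb T$ be the circle group. By [NS], $TC(\mathbb S)$ is the equalizer of two ring maps
$$\varphi,\ \mathrm{can}:\mathbb S^{h\mathbb T}\to\mathbb S^{t\mathbb T}.$$
The Frobenius of $\mathbb S$ factors as $\mathbb S\to\mathbb S^{hC_p}\to\mathbb S^{tC_p}$ [NS, Example II.1.2]. Hence $\varphi=\mathrm{can}\circ[p]^*$, where $[p]:B\mathbb T\to B\mathbb T$ is induced by the $p$-th power map.

Let $\beta:\pi_{*+1}\mathbb S^{t\mathbb T}\to TC_*(\mathbb S)$ be the boundary map, and put $\partial=\beta(1)$. This class generates $TC_{-1}(\mathbb S)\cong\mathbb Z_p$, because it maps to the generator of $TC_{-1}(\mathbb F_p)\cong\mathbb Z_p$, which is also the boundary of $1$ [NS, IV.4].

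**Lemma 5.1.** *Multiplication by $\partial$ annihilates $\pi_*\Sigma P\subset TC_*(\mathbb S)$.*

*Proof.* Let $x\in\pi_*\Sigma P$. Its image $x'\in\pi_*\mathbb S^{h\mathbb T}$ lies in the reduced stable cohomotopy of $B\mathbb T$.

The self-map $[p]-1$ of $\Sigma^\infty B\mathbb T$ acts on $H_{2n}$ by $p^n-1$ for $n\ge1$. It is therefore a $p$-adic equivalence, and $x'=([p]^*-1)z$ for some $z$. Since $\beta$ is a map of $TC_*(\mathbb S)$-modules,
$$\partial x=\pm\beta(\mathrm{can}\,x')=\pm\beta\big((\varphi-\mathrm{can})z\big)=0.\qquad∎$$

Let $\Gamma$ be the absolute Galois group of $\mathbb Q_p$, and let $\kappa:\Gamma\to\mathbb Z_p^\times$ be the cyclotomic character.

**Lemma 5.2.** *The image $\chi$ of $\partial$ in $\pi_{-1}G=\operatorname{Hom}_{\rm cts}(\Gamma,\mathbb Z_p)$ is an unramified surjective character.*

*Proof.* By (a), the image of $\pi_1\Sigma P$ has finite index in $TC_1(\mathbb Z)$. By Lemma 5.1 and (b), the cup product of $\chi$ with the Kummer class of any unit is therefore zero in $H^2(\mathbb Q_p;\mathbb Z_p(1))=\mathbb Z_p$. By local class field theory, $\chi$ is unramified.

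It remains to see that $\chi$ is not divisible by $p$. For odd $p$, the class $\partial$ generates $\pi_{-1}$ of the summand $\Sigma^{-1}\ell$ in (b), and it remains a generator after localization. For $p=2$, it maps to a generator under $G\to\Sigma LF\to\Sigma KU$, by (7). ∎

**Lemma 5.3.** *Let $n\ge2$ be even. Multiplication by $\partial$ is a surjection $TC_{2n+1}(\mathbb Z)\to TC_{2n}(\mathbb Z)\cong\mathbb Z/w_n$. If $p=2$, it is nonzero on the element $\tau$ of order $2$.*

*Proof.* Up to sign, the map is cup product with $\chi$. By local Tate duality, it is onto if
$$\chi\cup-:H^0(\mathbb Q_p;\mathbb Q_p/\mathbb Z_p(-n))\to H^1(\mathbb Q_p;\mathbb Q_p/\mathbb Z_p(-n))$$
is injective. The $p$-power cyclotomic extension of $\mathbb Q_p$ is totally ramified, so some $\sigma\in\Gamma$ has $\kappa(\sigma)=1$ and $\chi(\sigma)$ a unit. Every coboundary vanishes at $\sigma$. For $a\neq0$ the cocycle $\gamma\mapsto\chi(\gamma)a$ does not. This proves injectivity.

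Now let $p=2$ and $w=w_n$. The class $\tau$ is represented by the cocycle $(\kappa^{n+1}-1)/2$. Reduce it to $\mathbb Z/w(n+1)\cong\mathbb Z/w(1)$. Then
$$\frac{\kappa^{n+1}-1}2\equiv\frac{\kappa-1}2+\frac w2\,\varepsilon\pmod w,\qquad\varepsilon=\frac{\kappa^n-1}w\bmod2.$$
The character $\varepsilon$ vanishes exactly when $\kappa\equiv\pm1\pmod8$, so it is the quadratic character of $\mathbb Q_2(\sqrt2)$. The two summands are thus the Kummer cocycles modulo $w$ of $-1$ and of $2^{w/2}$.

On Kummer classes, cup product with $\chi$ is a unit times the valuation. So $\chi\cup\tau$ reduces to $w/2\ne0$ in $H^2(\mathbb Q_2;\mathbb Z/w(1))=\mathbb Z/w$. ∎

## 6. The image of linearization

Let $N$ be the set of positive even integers divisible by $p-1$. For $n\in N$ there is a class $y_n\in\pi_{2n}P$ of Hurewicz degree $n!$. At $2$ this is Proposition 3.5(4). At odd primes it follows from (c), since the image of $J$ in degree $2n+1$ has no odd torsion. The class $y_n$ generates $\pi_{2n}P$ modulo torsion.

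**Proposition 6.1.** *For $n\in N$ the sequence*
$$\pi_{2n}P\xrightarrow{\ \lambda\ }TC_{2n+1}(\mathbb Z)\xrightarrow{\ \partial\ }TC_{2n}(\mathbb Z)\to0$$
*is exact.*

*Proof.* By Lemmas 5.1 and 5.3, it suffices to show that $\lambda(y_n)$ generates $\ker\partial$. Call $n$ *good* if it does.

**Step 1. There is a map $\phi:TC(\mathbb Z)\to\Sigma KU$ whose image on $\pi_{2n+1}$ is $2\mathbb Z_p$ for all $n\in N$.**

For odd $p$ we have $2\mathbb Z_p=\mathbb Z_p$. Project to the summand $\Sigma^{2p-1}\ell$ and map it to $\Sigma KU$ in the standard way.

Let $p=2$. Since $(1-\psi^{-1})c=0$, sequence (3) gives a map $\phi_0:LK(\mathbb Z)\to\Sigma^{-1}KU$ that restricts to $1-\psi^{-1}$ on $\Sigma^{-1}KU$.

The map $\pi_{2n+2}KU\to K_{2n+1}(\mathbb Z)$ is an isomorphism modulo torsion. Indeed, its cokernel is $\pi_{2n+1}KO$, which is hit by the finite group $\pi_{2n+1}\mathbb S$. As $1-\psi^{-1}$ acts by $2$ on $\pi_{2n+2}KU$, the image of $\phi_0$ on $\pi_{2n+1}$ is $2\mathbb Z_2$.

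The obstruction to extending $\phi_0$ over $G$ lies in
$$KU^{-1}(LF)=\ker\big(\delta^*:KU^0(\Sigma^4KO)\to KU^0(KU)\big).$$
This group is zero. The map $r_4^*$ is injective because $KU^{-1}(\Sigma^2KO)=0$. Precomposition with $\psi^3-1$ is injective because operations are detected on positive homotopy groups. So $\phi_0$ extends, and Bott periodicity gives $\phi$.

Finally, $K_{2n+1}(\mathbb Z)\to TC_{2n+1}(\mathbb Z)$ is an isomorphism modulo torsion. For $4\mid n$ it is an isomorphism, by the table. For $n\equiv2\pmod4$ it embeds $\mathbb Z_2$ in $\mathbb Z_2\oplus\mathbb Z/2$ with index at most $2$, so

$$TC_{2n+1}(\mathbb Z)=K_{2n+1}(\mathbb Z)\oplus\langle\tau\rangle.\tag{11}$$

Thus $\phi$ and $\phi_0$ have the same image on $\pi_{2n+1}$.

**Step 2. Reformulation in terms of a measure.**

Let $u$ generate $TC_{2n+1}(\mathbb Z)$ modulo torsion. By Lemma 5.3, $\ker\partial$ is free of rank one. It is generated by $w_nu$ for odd $p$, and by $(w_n/2)u+\tau$ for $p=2$, where $w_n\ge8$. In both cases $\phi$ maps $\ker\partial$ isomorphically onto $w_n\mathbb Z_p$.

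Write $\phi\lambda=a/(H-1)+\mu\in KU^0(P)$. Since $B_{n+1}=0$ for $n\in N$, formula (5) gives
$$M(n):=\phi\lambda(y_n)=\int z^n\,d\mu.$$
By Lemma 5.1, $M(n)\in w_n\mathbb Z_p$ for all $n\in N$. Moreover, $n$ is good exactly when $M(n)/w_n$ is a unit.

**Step 3. Some good values.**

For odd $p$, the value $n=p-1$ is good. Indeed, $\lambda(y_{p-1})$ generates the image of $TC_{2p-1}(\mathbb S)$ in $TC_{2p-1}(\mathbb Z)\cong\mathbb Z_p$. That image has index at most $p$ by (a), and it lies in $\ker\partial$, which has index $p$.

For $p=2$, every $n\equiv2\pmod4$ is good. By Proposition 3.5(4), $\lambda(y_n)$ does not come from $K_{2n+1}(\mathbb Z)$. By (11), every element of $2\ker\partial$ does.

**Step 4. All values are good.**

This is a Kummer congruence argument. Take $n=2(p-1)p^i$ and let $i\to\infty$. Then $z^n$ converges uniformly to the indicator function of $\mathbb Z_p^\times$, and $w_n\to0$ $p$-adically. Since $M(n)\in w_n\mathbb Z_p$, we obtain $\mu(\mathbb Z_p^\times)=0$. Hence for all $n\in N$,

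$$\frac{M(n)}{w_n}=\int_{\mathbb Z_p^\times}\frac{z^n-1}{w_n}\,d\mu\ +\ \frac1{w_n}\int_{p\mathbb Z_p}z^n\,d\mu.\tag{12}$$

Modulo $p$, the function $z\mapsto(z^n-1)/w_n$ is a nonzero homomorphism from $\mathbb Z_p^\times/\text{torsion}\cong\mathbb Z_p$ to $\mathbb F_p$. Any two such homomorphisms are proportional. So whether the first term of (12) is a unit does not depend on $n$.

The second term lies in $(p^n/w_n)\mathbb Z_p$. We have $v_p(w_n)=1+v_p(n)$ for odd $p$, and $v_2(w_n)=2+v_2(n)$. So the second term is divisible by $p$, except possibly when $p=2$ and $n\in\{2,4\}$.

The good value $n=p-1$ for odd $p$, or $n=6$ for $p=2$, now shows that the first term is always a unit. Hence every $n$ is good, apart from the two possible exceptions.

Let $p=2$. The value $n=2$ is good by Step 3. For $n=2$ the second term of (12) lies in $\mathbb Z_2$, because the other two terms do. It is congruent to $\mu(2\mathbb Z_2^\times)/2$ modulo $\mathbb Z_2$, so $\mu(2\mathbb Z_2^\times)$ is even. For $n=4$ the second term is congruent to $\mu(2\mathbb Z_2^\times)$ modulo $2$, and so it is even. Thus $n=4$ is good as well. ∎

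### Proof of Theorem C

Sequence (1) is exact at every prime, by [BM, Theorem 1.1] and Theorem B. Therefore
$$\operatorname{coker}\big(K_m(\mathbb S)\to K_m(\mathbb Z)\big)\cong\operatorname{coker}\big(TC_m(\mathbb S)\to TC_m(\mathbb Z)\big).$$

Suppose $m=2n+1$ with $n\in N$. By Proposition 6.1, this cokernel is the quotient of $\mathbb Z/w_n$ by $\partial$ times the image of $\pi_m\mathbb S$ in $TC_m(\mathbb Z)$.

- For odd $p$ that image is zero, since $TC_m(\mathbb Z)$ is torsion-free.
- For $p=2$ and $n\equiv2\pmod4$ it is zero, since $K_m(\mathbb Z)$ is torsion-free.
- For $p=2$ and $4\mid n$ it is $\langle\tau\rangle$, by (e) and the isomorphism $K_m(\mathbb Z)\cong TC_m(\mathbb Z)$.

By Lemma 5.3, the cokernel is $\mathbb Z/w_n$ in the first two cases and $\mathbb Z/(w_n/2)$ in the third.

Now consider the remaining degrees. For odd $p$, the map $TC_m(\mathbb S)\to TC_m(\mathbb Z)$ is onto in all of them, by [BM, Theorem 3.2 and Lemma 4.2], the latter due to [KR]. This agrees with the statement, since $p\nmid w_{2k}$ when $(p-1)\nmid2k$. For $p=2$, the unit $\pi_m\mathbb S\to K_m(\mathbb Z)$ is already onto unless $m\equiv3\pmod8$, and that case is (10). Combining the primes proves the theorem. ∎
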